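\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[On fixed loci in singular moduli spaces of sheaves]{On fixed loci of symplectic involutions of singular moduli spaces of sheaves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

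\begin{abstract}
Let $v$ be a Mukai vector of square two on a K3 surface. For $k\geq 3$, every locally trivial deformation of the singular moduli space $M(kv)$ has a symplectic involution which acts trivially on second cohomology. We classify the fixed components which can be distinguished from the relative Prym variety by a line bundle. For $k=4$ they are the two-neighbours of a fourfold of $K3^{[2]}$-type. For $k=5$ they are manifolds of $K3^{[5]}$-type and small contractions of O'Grady's tenfolds. Every manifold of $K3^{[5]}$-type is bimeromorphic to one of these components.
\end{abstract}

\maketitle

\section{Introduction}

Automorphisms of irreducible holomorphic symplectic (ihs) manifolds are usually found through their action on the second cohomology lattice, which says little about their geometry. An example is the classification by Beri and Cattaneo \cite{BC} of the birational automorphisms of $S^{[n]}$, for a K3 surface $S$ of Picard rank one. Their list contains symplectic involutions acting as $-\id$ on the discriminant group. On the Mukai lattice, such an involution is $-\id$ on a sublattice of rank two containing the Mukai vector, and the identity on its complement.

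This paper is about the extreme case, in which the sublattice has rank one. It is then spanned by a vector $v$ of square two, and the second cohomology does not see the involution at all. On the fourfold $M(v)$ the involution is the identity. On the singular moduli spaces $M(kv)$, $k\geq 3$, it is non-trivial, and it survives on all their locally trivial deformations. We show that, for $k=5$, its fixed locus contains tenfolds of two different deformation types, $K3^{[5]}$ and OG10.

We say that a compact K\"ahler variety $M$ is \emph{of type $M_k$} if it is a locally trivial deformation of $M(kv)$, with $v^2=2$ and $k\geq3$. It has dimension $2k^2+2$. Its most singular locus is a fourfold $X$ of $K3^{[2]}$-type, and
\[
L:=H^2(M,\IZ)\cong H^2(X,\IZ)\cong\Lambda\oplus\IZ\delta,\qquad \Lambda=U^{\oplus3}\oplus E_8(-1)^{\oplus2},\quad \delta^2=-2 .
\]
There is a unique automorphism $\tau\neq\id$ of $M$ acting trivially on $L$, and it is an involution (Section \ref{sec: inv}). By a \emph{fixed component} we mean an irreducible component of the fixed locus of $\tau$ which meets $M^{\reg}$. Exactly one of them, the relative Prym variety $P$, has dimension $k(k+3)$. By comparing the action of $\tau$ on the fibres of line bundles over $Y$ and over $P$, we attach to each fixed component $Y$ a character $\theta_Y\in\Hom(L,\IZ/2\IZ)$. We call $Y$ \emph{twisted} if $\theta_Y\neq0$.

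A character $\theta$ is \emph{even} or \emph{odd} according to the value $\theta(\delta)$. If $\theta$ is odd, write $\theta|_\Lambda=(y,-)$ with $y\in\Lambda$, and set $\epsilon(\theta)=y^2/2\in\IZ/2\IZ$. If $\theta\neq0$ is even, the \emph{two-neighbour} $L_\theta$ is the unique even lattice other than $L$ which contains $\ker\theta$ with index two. Our result is the following.

\begin{theorem}\label{thm: main}
Let $M$ be of type $M_k$. Every twisted component has dimension $k(k-3)$. The map $Y\mapsto\theta_Y$ is a bijection from the set of twisted components onto the set of
\begin{itemize}
\item odd characters with $\epsilon=1$, if $k=3$;
\item non-zero even characters, if $k$ is even;
\item odd characters, if $k\geq5$ is odd.
\end{itemize}
For $k=4,5$ the component $Y$ with character $\theta$ is as follows.
\begin{enumerate}
\item[($i$)] If $k=4$, then $Y\subset M^{\reg}$ is an ihs manifold of $K3^{[2]}$-type and $H^2(Y,\IZ)\cong L_\theta$. There are $2^{22}-1$ such components.
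\item[($ii$)] If $k=5$ and $\epsilon(\theta)=0$, then $Y\subset M^{\reg}$ is an ihs manifold of $K3^{[5]}$-type and $H^2(Y,\IZ)\cong\ker\theta$. There are $2^{10}(2^{11}+1)$ such components.
\item[($iii$)] If $k=5$ and $\epsilon(\theta)=1$, then the normalization of $Y$ is a small contraction of an ihs manifold $W$ of OG10-type. The contracted curves are dual to multiples of a primitive class $e$ of square $-24$ and divisibility $3$, and $e^\perp\cong\ker\theta$. There are $2^{10}(2^{11}-1)$ such components.
\end{enumerate}
These isomorphisms are Hodge isometries, given by one half of the restriction map.

Conversely, every manifold of $K3^{[5]}$-type is bimeromorphic to a component as in $(ii)$. Every manifold of OG10-type with a primitive $(1,1)$-class of square $-24$ and divisibility $3$ is bimeromorphic to a component as in $(iii)$.
\end{theorem}

No projectivity is assumed. In particular a very general $M$ of type $M_4$ or $M_5$ contains ihs manifolds in its smooth locus. By contrast, a very general manifold of $K3^{[n]}$-type has no proper subvariety of positive dimension \cite{Ver}.

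The involution $\tau$ is a Prym involution, in the sense of Markushevich--Tikhomirov \cite{MT} and Arbarello--Sacc\`a--Ferretti \cite{ASF}, whose subject is the component $P$. Carini \cite{Car} observed that Prym involutions of singular moduli spaces can act trivially on $H^2$. Denisi and Onorati \cite{DO} study the group of such automorphisms. We claim no novelty for Section \ref{sec: inv}; our contribution is the description of the other components. For finite order symplectic automorphisms of smooth moduli spaces, see \cite{KMO}. The two Jacobian fibrations over the plane conics which appear in Section \ref{sec: 45} are those used by de Cataldo, Rapagnetta and Sacc\`a \cite{dCRS} to compare OG10 with $K3^{[5]}$. What is new here is that they can be embedded in a single variety, with which they deform in $21$ directions, even after the fibrations are lost. Different constructions of these two deformation types from a fourfold of $K3^{[2]}$-type, as moduli spaces of bundles on it, are due to O'Grady \cite{OG} and Bottini \cite{Bot}.

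The theorem has limits. We do not decide whether $P$ is the only component with trivial character. We reach only a divisor in the moduli of OG10-type manifolds, and we do not identify the components for $k\geq6$. We also do not obtain any new case of Voisin's conjecture on constant cycle subvarieties \cite{Voi}, which was one motivation for this work.

In Section \ref{sec: inv} we construct $\tau$ on one well-chosen moduli space and deform it. The bijection is proved in Section \ref{sec: class}, by counting self-dual sheaves on reducible curves and using monodromy. Section \ref{sec: 45} treats the cases $k=4,5$, and Section \ref{sec: ex} gives examples. Two lemmas on lattices are in Appendix \ref{sec: app}.

\section{The involution}\label{sec: inv}

\subsection{A special moduli space}

Fix $k\geq3$ and an integer $s>k^2$. Let $S$ be a K3 surface whose N\'eron--Severi lattice has a basis $H,D_1$ with
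\[
H^2=2,\qquad H\cdot D_1=1,\qquad D_1^2=-2s .
\]
We take $S$ very general, so that $\pm\id$ are the only Hodge isometries of its transcendental lattice. A class $C\notin\IZ H$ with $C^2\geq-2$ satisfies $(C\cdot H)^2\geq4s-3>4k^2$. Hence we may assume that $H$ is ample and defines a double cover $\pi\colon S\to\IP^2$ branched along a smooth sextic. Moreover, all components of curves in $|jH|$, $j\leq k$, have class in $\IZ H$. Let $\iota$ be the covering involution and $R\in|3H|$ the ramification curve, which has genus $10$. We have $\iota^*D=(D\cdot H)H-D$ for all $D\in\NS(S)$.

Let $\tL$ be the Mukai lattice of $S$ and $v=(0,H,0)$. For $j\leq k$, let $M_j$ be the moduli space of $H$-semistable sheaves with Mukai vector $jv$. Tensoring with $H$ replaces $v$ by $(0,H,2)$, and by the remark on components the polarization $H$ is generic for the multiples of this vector. We use the following facts.
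\begin{itemize}
\item $M_k$ is a simply connected irreducible symplectic variety with locally factorial terminal singularities. Its smooth locus is the stable locus \cite{KLS,PR1}.
\item The determinant map $\lambda\colon v^\perp\to H^2(M_k,\IZ)$ is a Hodge isometry, compatible with direct sums of sheaves \cite{PR2}. We identify $L=v^\perp$.
\item The locally trivial monodromy group of $M_k$ is $O^+(L)$ \cite{OPR}.
\item The support map $p\colon M_k\to|kH|$ is a Lagrangian fibration, and all its fibres are isotropic \cite{Sch}. The class $f=p^*\cO(1)$ equals $\pm(0,0,1)$.
\end{itemize}

Set $\mathbb D(F)=\iota^*R\mathcal Hom(F,\cO_S)[1]$. On pure one-dimensional sheaves this is $\iota^*\mathcal Ext^1(F,\cO_S)$, and it defines a regular involution $\tau$ of $M_j$, which covers the action of $\iota$ on $|jH|$ (see \cite{ASF}). A line bundle $F$ on a curve $Z$ is sent to $\iota^*(F^{-1}\otimes\omega_Z)$. The functor $\mathbb D$ acts on $\tL$ by $x\mapsto(x,v)v-x$, so it is $-\id$ on $v^\perp$. Serre duality gives $\tau^*\lambda(x)=-\lambda(\mathbb Dx)$. Thus $\tau$ acts trivially on $L$, and in particular it is symplectic.

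For $j=1,2$, a general curve in $|jH|$ is hyperelliptic with involution $\iota$, hence $\tau$ is the identity on $M_1$ and $M_2$. The fixed locus of $\iota$ in $|kH|$ is the union of two linear spaces,
\[
B_+=\pi^*|\cO_{\IP^2}(k)|,\qquad B_-=R+\pi^*|\cO_{\IP^2}(k-3)|,\qquad \dim B_\pm=\frac{k(k\pm3)}2 .
\]
We write $\Aut_0$ for the group of automorphisms acting trivially on $H^2$.

\begin{prop}\label{prop: aut0}
We have $\Aut_0(M_k)=\{\id,\tau\}$.
\end{prop}

\begin{proof}
An element $g\in\Aut_0(M_k)$ fixes an ample class, so it has finite order. It fixes $f$, so it acts linearly on $|kH|$. The fibre of $p$ over a smooth curve is an abelian variety, while the fibre over an integral nodal curve is not. Hence $g$ preserves the dual hypersurface of $S\subset|kH|^\vee$. By biduality it induces an automorphism of $(S,H)$.

After composing with $\iota$, such an automorphism is trivial on $\NS(S)$. It cannot be $-\id$ on the transcendental lattice, because the discriminant $4s+1$ is odd and larger than one. So it is trivial, and after composing $g$ with $\tau$ we may assume that $g$ acts trivially on $|kH|$.

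Since $g$ is symplectic, it acts trivially on the Lie algebra of a smooth fibre. It is therefore the translation by a monodromy invariant element of $H_1(C,\IQ/\IZ)$, where $C\in|kH|$ is smooth. By the Picard--Lefschetz formula this element is orthogonal to all vanishing cycles. These generate $H_1(C,\IZ)$, because $S$ is simply connected. Thus $g=\id$.
\end{proof}

\subsection{Deformations}

All varieties of type $M_k$ are $\IQ$-factorial and terminal. The period map of each connected component of their marked moduli space is surjective \cite[Theorem 1.1]{BL2}. The next statement is due to Hassett and Tschinkel \cite[Theorem 2.1]{HT} for manifolds; see \cite{DO} for the singular setting. We recall the argument in the case that we need.

\begin{prop}\label{prop: locsys}
In a locally trivial family of varieties of type $M_k$, the groups $\Aut_0$ form a local system.
\end{prop}

\begin{proof}
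By the local Torelli theorem, an element of $\Aut_0(M)$ acts trivially on the base of the universal locally trivial deformation. So it extends to the nearby fibres.

Conversely, take $g_i\in\Aut_0(M_{t_i})$ with $t_i\to0$. Their graphs have bounded volume, so a subsequence converges to a cycle on $M\times M$ which acts as the identity on $H^2$. As in the proof that inseparable marked varieties are bimeromorphic \cite[\S6]{BL2}, this cycle is the graph of a bimeromorphic map $\phi$ plus components dominating neither factor. The map $\phi$ is an isomorphism in codimension one, and $\phi^*$ is an isometry. For a K\"ahler class $\omega$, the difference $E=\omega-\phi^*\omega$ is the class of an effective real divisor, and $(E,\omega+\phi^*\omega)=0$. If $E\neq0$, both $(E,\omega)$ and $(E,\phi^*\omega)$ are positive. Hence $E=0$, and $\phi\in\Aut_0(M)$. Comparing volumes, the limit cycle is the graph of $\phi$. Since $M$ has no vector fields, $g_i$ is the extension of $\phi$ for large $i$.
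\end{proof}

Thus every $M$ of type $M_k$ has a unique non-trivial $\tau\in\Aut_0(M)$, and these involutions fit together in families. In a locally trivial family, vector fields on the base lift locally to the total space. Averaging the lifts under $\tau$ and integrating them gives equivariant local trivializations. So the fixed loci, their irreducible components and the normalizations of these all form locally trivial families. In particular, monodromy permutes the fixed components, and we can study them on $M_k$.

\section{Classification of the twisted components}\label{sec: class}

\subsection{Dimensions and characters}

\begin{lemma}\label{lemma: dim}
Every fixed component of $M_k$ has dimension $k(k+3)$ or $k(k-3)$. There is exactly one component $P$ of dimension $k(k+3)$, and $p(P)=B_+$. A component $Y$ with $p(Y)\subset B_-$ has dimension $k(k-3)$ and satisfies $p(Y)=B_-$.
\end{lemma}

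\begin{proof}
Let $F$ be stable, with an isomorphism $\varphi\colon F\to\mathbb DF$. Then $T(a)=\varphi^{-1}\mathbb D(a)\varphi$ is a graded anti-involution of $\Ext^*(F,F)$, and the differential of $\tau$ on $\Ext^1(F,F)$ is $-T$. Clearly $T$ is the identity on $\Ext^0$. For $a,b\in\Ext^1$ we have $T(ab)=-T(b)T(a)$, and the pairing $(a,b)\mapsto\tr(ab)$ is skew and preserved by $d\tau$. Hence $T$ is also the identity on $\Ext^2$. The Lefschetz number of $T$ is therefore $2+\tr(d\tau)$.

The isomorphism $\varphi$ identifies $R\Hom(F,F)$ with $R\Gamma(S,\iota^*F\otimes^{L}F)[-1]$. Up to a global sign, $T$ corresponds to the involution induced by $\iota$ and the exchange of the two factors. On the fixed curve $R$, the trace of this exchange is the Adams operation $\psi^2[F|^L_R]$. This class has rank zero and degree $2\,kH\cdot R=12k$. The normal bundle of $R$ contributes a factor $\frac12$ in the holomorphic Lefschetz formula, so $2+\tr(d\tau)=\pm6k$. The fixed locus thus has dimension
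\[
\tfrac12\left(2k^2+2+\tr(d\tau)\right)=k^2\pm3k
\]
at $F$.

A fixed component $Y$ is symplectic along $Y\cap M_k^{\reg}$, and the fibres of $p$ are isotropic. Hence $\dim Y\leq2\dim p(Y)$. This proves the last claim, and shows that a component of dimension $k(k+3)$ dominates $B_+$. A general $\Gamma'\in B_+$ is a ramified double cover of a smooth plane curve. The line bundles $F$ on $\Gamma'$ with $F\otimes\iota^*F\cong\omega_{\Gamma'}$ form a torsor under the Prym variety, which is connected \cite{Mum}. This gives the existence and uniqueness of $P$.
\end{proof}

Let $M$ be of type $M_k$, and let $\mathcal L$ be a topological line bundle on $M$. We have $\tau^*\mathcal L\cong\mathcal L$. Since $H^1(M,\IZ)=0$ and $\tau$ has fixed points, we can rescale this isomorphism so that it lifts $\tau$ to an involution of $\mathcal L$. Two lifts differ by a function $u=e^w$ with $w+\tau^*w$ constant, so $u$ takes the same value at all fixed points. The following definition therefore makes sense.

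\begin{defi}
For a fixed point $z\in M$, the character $\theta_z\in\Hom(L,\IZ/2\IZ)$ vanishes on $c_1(\mathcal L)$ if and only if $\tau$ acts with the same sign on $\mathcal L_z$ and on $\mathcal L|_P$.
\end{defi}

The character is locally constant in $z$, and we write $\theta_Y$ for its value on a component $Y$. It is compatible with parallel transport. On $M_k$ we have $\theta_z(f)=1$ if and only if $p(z)\in B_-$, because $\iota$ acts on $\cO(1)$ with opposite signs over $B_+$ and $B_-$.

\subsection{Sheaves on anti-invariant curves}

Let $k\geq4$ and $m=k-3$. A general member of $B_-$ is a nodal curve $Z=R\cup\Gamma$, where $\Gamma=\pi^{-1}(C)$ and $C$ is a smooth plane curve of degree $m$. The $6m$ nodes are the ramification points of $\Gamma\to C$.

For $A\in\Pic(\Gamma)$, the fibre of $A\otimes\iota^*A^{-1}$ at each of these points is canonically trivial. Let $N(A)\in\Pic(Z)$ be the line bundle obtained by gluing $A\otimes\iota^*A^{-1}$ to $\cO_R$ along these trivializations.

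\begin{lemma}\label{lemma: count}
The homomorphism $N$ has kernel $\pi^*\Pic(C)$. There are at most $2^{21}$ fixed components $Y$ with $\theta_Y(f)=1$. If $k=3$, there are $2^{20}$.
\end{lemma}

\begin{proof}
If $k=3$, then $B_-=\{R\}$ and the fixed sheaves on $R$ are its $2^{20}$ theta characteristics. Assume $k\geq4$.

The bundle $N(A)$ is trivial if and only if there is an isomorphism $A\to\iota^*A$ which is the identity at all ramification points. This means that $A$ descends to $C$.

Let $F$ be a fixed stable sheaf on $Z$. It has a perfect pairing $F\otimes\iota^*F\to\omega_Z$. Since $F$ is simple, this pairing is symmetric or skew with respect to the natural action of $\iota$ on $\omega_Z$. It is symmetric, as one sees at a general point of $R$. Suppose that $F$ is not locally free at a node. Then $F$ and its pairing come from the normalization at that node. On the branch of $\Gamma$ we obtain a fixed point at which $F$ is a line bundle and $\iota$ acts by $-1$ on the dualizing sheaf. This forces the pairing to be skew, a contradiction. So $F$ is a line bundle.

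The fixed stable sheaves on $Z$ thus lie in a torsor under the group
\[
G=\{F\in\Pic(Z)\mid F\otimes\iota^*F\cong\cO_Z\}.
\]
All members of this torsor are stable: their restrictions to $R$ and $\Gamma$ have degrees $3k$ and $mk$, so the maximal subsheaves on $R$ and on $\Gamma$ have $\chi=-3m<0$.

Restriction to $R$ maps $G$ to the two-torsion of $\Pic(R)$, which has order $2^{20}$. We claim that the kernel is the image of $N$. Let $F$ be in the kernel. Trivialize $F|_R$, and scale the pairing $b\colon F\otimes\iota^*F\to\cO_Z$ so that it equals $1$ on $R$. For a rational section $t$ of $F|_\Gamma$, the function $b(t,\iota^*t)$ is $\iota$-invariant. By Tsen's theorem it is a norm from $\IC(\Gamma)$, so we may assume $b(t,\iota^*t)=1$. Then the divisor of $t$ is $E-\iota^*E$, for some $E$ supported away from the nodes, and $t$ takes the values $\pm1$ at the nodes. If $E'$ is the sum of the nodes where the value is $-1$, then $F\cong N(\cO_\Gamma(E+E'))$. This proves the claim.

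The group $\Pic(\Gamma)/\pi^*\Pic(C)$ has two connected components, so $G$ has at most $2^{21}$. By Lemma \ref{lemma: dim}, each component $Y$ with $\theta_Y(f)=1$ contains a connected component of the torsor. Distinct components are disjoint in $M_k^{\reg}$, and the bound follows.
\end{proof}

Choose $D\in\NS(S)$ with $D\cdot H=k$. This is where we use the class $D_1$. Since $D+\iota^*D=kH$, the sheaf $\cO_Z(D)$ is fixed by $\tau$. For $d=0,1$, let $Y_d$ be the fixed component which contains the sheaves
\begin{equation}\label{eq: param}
\cO_Z(D)\otimes N(A),\qquad Z=R\cup\Gamma \text{ general},\quad A\in\Pic^d(\Gamma).
\end{equation}
For $k=3$ we only define the point $Y_0=\{\cO_R(D)\}$.

As $\tL$ is unimodular, $\Hom(L,\IZ/2\IZ)=\tL/(2\tL+\IZ v)$. The character $[a]$ is odd if and only if $(a,v)$ is odd, and then $\epsilon([a])=a^2/2$ (see Appendix \ref{sec: app}).

\begin{lemma}\label{lemma: char}
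Let $a_0$ be the Mukai vector of $\cO_S(D)$ and $a_1=a_0-(0,0,1)$. Then $\theta_{Y_d}=[a_d]$. Moreover $(a_d,v)=k$, $a_0^2=-2$ and $a_1^2=0$.
\end{lemma}

\begin{proof}
Consider the pencil spanned by general curves $Z\in B_-$ and $\Gamma'\in B_+$. The involution $\iota$ acts on it with fixed points $Z$ and $\Gamma'$. Every point of $|kH|\setminus(B_+\cup B_-)$ lies on exactly one line joining $B_-$ and $B_+$. Non-integral curves have codimension at least $2k-3\geq3$ in $|kH|$. Hence all members of our pencil other than $Z$ are integral.

Let $\rho\colon\widehat S\to S$ be the blow-up of the base points. If $k\geq4$, choose a base point $x\in\Gamma$, and note that $x\neq\iota x$. Put
\[
\mathcal F_0=\rho^*\cO_S(D),\qquad \mathcal F_1=\mathcal F_0(E_x-E_{\iota x}),
\]
where $E_x$ and $E_{\iota x}$ are the exceptional curves. Restriction to the members of the pencil gives morphisms $u_d\colon\IP^1\to M_k^{\reg}$. They are equivariant, because $\mathcal F_d\otimes\iota^*\mathcal F_d=\rho^*\cO_S(kH)$ restricts to the dualizing sheaf of each member. We have $u_d(\Gamma')\in P$. Also $u_0(Z)=\cO_Z(D)$ and $u_1(Z)=\cO_Z(D)\otimes N(\cO_\Gamma(x))$, so $u_d(Z)\in Y_d$.

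For an equivariant line bundle on $\IP^1$, the signs at the two fixed points agree if and only if the degree is even. By Riemann--Roch, $\deg u_d^*\lambda(y)=\pm(y,a)$ for $y\in v^\perp$, where $a$ is the Mukai vector of $R\rho_*\mathcal F_d$. This direct image is $\cO_S(D)$ for $d=0$, and $\mathcal I_{\iota x}(D)$ for $d=1$. So $a=a_d$. The numerical statements are immediate.
\end{proof}

\begin{prop}\label{prop: bij}
The map $Y\mapsto\theta_Y$ is a bijection from the twisted components onto the set of characters listed in Theorem \ref{thm: main}. All twisted components have dimension $k(k-3)$.
\end{prop}

\begin{proof}
The map is equivariant for the monodromy action. By Lemma \ref{lemma: orbits}, $O^+(L)$ has three orbits on non-zero characters: the even ones, the odd ones with $\epsilon=0$, and the odd ones with $\epsilon=1$. They contain respectively $2^{21}$, $2^{20}$ and $2^{20}$ characters with $\theta(f)=1$.

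By Lemma \ref{lemma: char}, every orbit listed in the theorem is in the image. These orbits account for $2^{21}$ characters with $\theta(f)=1$ if $k\geq4$, and for $2^{20}$ if $k=3$. By Lemma \ref{lemma: count}, each of these characters is attained exactly once, and no other character with $\theta(f)=1$ is attained. Since each of the three orbits contains characters with $\theta(f)=1$, equivariance gives the bijection. The dimension is given by Lemma \ref{lemma: dim}, because $\theta_P=0$.
\end{proof}

\section{The components for $k=4,5$}\label{sec: 45}

\subsection{Singularities and deformation types}

By Proposition \ref{prop: bij} and monodromy, it is enough to study $Y_0$ for $k=4$, and $Y_0,Y_1$ for $k=5$. In the second case $\epsilon(\theta_{Y_0})=1$ and $\epsilon(\theta_{Y_1})=0$.

\begin{lemma}\label{lemma: avoid}
The component $Y_0$ for $k=4$ and the component $Y_1$ for $k=5$ are contained in $M_k^{\reg}$.
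\end{lemma}

\begin{proof}
For $j\geq3$, the most singular locus $\{x^{\oplus j}\mid x\in M_1\}$ of $M_j$ is connected and pointwise fixed. Its character is monodromy invariant, hence zero by Lemma \ref{lemma: orbits}.

Let $F\in M_k$ be a polystable fixed sheaf which is not stable. Recall that $M_1$ and $M_2$ are connected and pointwise fixed. If all stable summands of $F$ have class $v$ or $2v$, then $F$ can be joined to $x^{\oplus k}$ inside the fixed locus, and $\theta_F=0$.

Otherwise, as $k\leq5$, we have $F=F'\oplus F''$, with $F'\in M_j$ stable and fixed, $3\leq j<k$, and $F''\in M_{k-j}$. We can move $F''$ to $x^{\oplus(k-j)}$ without changing the character. The map $M_j\to M_k$ which adds $x^{\oplus(k-j)}$ is equivariant, induces the identity on $v^\perp$, and sends $x^{\oplus j}$ to $x^{\oplus k}$. Hence $\theta_F=\theta_{F'}$.

Now apply Proposition \ref{prop: bij} to $M_j$. If $k=4$, then $\theta_F$ is zero or odd. If $k=5$, then $\theta_F$ is even, or odd with $\epsilon=1$. In neither case is it the character of the component in the statement.
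\end{proof}

\begin{lemma}\label{lemma: sympl}
For every $k$, the normalization $Y^\nu$ of a fixed component $Y\subset M_k$ is a symplectic variety.
\end{lemma}

\begin{proof}
By \cite{Kal}, $M_k$ has a finite stratification by smooth symplectic leaves. The Hamiltonian vector fields of local $\tau$-invariant functions are tangent to each leaf $\Sigma$. They are also tangent to the fixed locus, and hence to $Y$. At a fixed point of $\Sigma$ they span the tangent space of the symplectic manifold $\Sigma^\tau$. So $Y\cap\Sigma$ is a union of connected components of $\Sigma^\tau$, which have even dimension. It follows that $Y\setminus M_k^{\reg}$ has codimension at least two in $Y$.

The symplectic form of $M_k$ extends to a resolution which is an isomorphism over $M_k^{\reg}$. Its restriction to $Y\cap M_k^{\reg}$ is non-degenerate, and extends to a resolution of the strict transform of $Y$. This proves the lemma.
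\end{proof}

Let $W\to Y^\nu$ be a $\IQ$-factorial terminalization \cite{BCHM}. In the cases of Lemma \ref{lemma: avoid} we have $W=Y$.

\begin{prop}\label{prop: types}
The variety $W$ is an ihs manifold. It is of $K3^{[2]}$-type if $k=4$ and $Y=Y_0$, of $K3^{[5]}$-type if $k=5$ and $Y=Y_1$, and of OG10-type if $k=5$ and $Y=Y_0$. The pullback of $f$ to $W$ is primitive.
\end{prop}

\begin{proof}
Here $m=1$ or $2$, so $C$ is a line or a conic, and $\Gamma$ is a general member of $|mH|$. It has genus $m^2+1$. The non-trivial elements of $\pi^*\Pic(C)$ have non-zero degree. By Lemma \ref{lemma: count}, formula \eqref{eq: param} therefore defines an injective morphism from the relative Picard variety of degree $d$, over an open subset of $|mH|$, to $Y_d$. Both varieties have dimension $k(k-3)$, so this morphism is birational.

This Picard variety is open in the moduli space with Mukai vector $(0,mH,d-m^2)$. In the three cases of the statement the vector is
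\[
(0,H,-1),\qquad(0,2H,-3),\qquad(0,2H,-4).
\]
The first two moduli spaces are ihs manifolds, of $K3^{[2]}$-type and $K3^{[5]}$-type. The third has a symplectic resolution of OG10-type \cite{PR0}. Call this ihs manifold $V$.

Now $W$ is a $\IQ$-factorial terminal symplectic variety birational to $V$. So it is smooth \cite{Nam}, and it is an ihs manifold deformation equivalent to $V$ \cite{Huy}. The birational map is an isomorphism in codimension one and commutes with the maps to $B_-\cong|mH|$. It takes the pullback of $f$ to the class $\pm(0,0,1)$ on $V$, which is primitive.
\end{proof}

\subsection{The lattices}

Keep one of the three cases, and let $\theta=\theta_Y$, $K=\ker\theta$ and $j\colon W\to M_k$ the natural map. Let $G_\theta\subset O^+(L)$ be the stabilizer of $\theta$. By Proposition \ref{prop: bij}, a loop of deformations with monodromy in $G_\theta$ takes $Y$ to itself. So the pullback $L\to H^2(Y^\nu,\IZ)$ intertwines this monodromy with an isometry of $H^2(Y^\nu,\IZ)$. Note also that $H^2(Y^\nu,\IZ)$ is primitive in $H^2(W,\IZ)$, by the relative base point free theorem.

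\begin{lemma}\label{lemma: isom}
The map $\phi=\frac12j^*\colon L_\IQ\to H^2(W,\IQ)$ is an isometric embedding.
\end{lemma}

\begin{proof}
The group $G_\theta$ has finite index in $O(L)$, so it acts absolutely irreducibly on $L_\IQ$. Hence $(j^*x,j^*y)=c\,(x,y)$ for some constant $c$.

Let $\alpha\in L$ be ample. By Riemann--Roch, $\alpha$ restricts to $(\alpha,f)$ times the theta class on the Jacobian of a smooth curve in $|kH|$. Now consider the sheaves \eqref{eq: param}, for fixed $Z$ and varying $A$. Their restrictions to $R$ and to the nodes are constant. Their restrictions to $\Gamma$ are $A^{\otimes2}$ times a fixed line bundle, because $\iota$ is the hyperelliptic involution of $\Gamma$. The same computation shows that $j^*\alpha$ restricts on $\Pic^d(\Gamma)$ to $4(\alpha,f)$ times the theta class.

Let $2n=\dim W$. The Fujiki constant of $W$ is $(2n-1)!!$ in all three cases, so
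\[
n!\,(j^*\alpha,j^*f)^n=\int_W(j^*\alpha)^n(j^*f)^n=n!\,\bigl(4(\alpha,f)\bigr)^n .
\]
Both pairings are positive, and $c=4$.
\end{proof}

\begin{prop}\label{prop: lattice}
The lattice $L'=\phi^{-1}(H^2(W,\IZ))$ equals $L_\theta$ if $k=4$, and $K$ if $k=5$.
\end{prop}

\begin{proof}
The lattice $L'$ is even and stable under $G_\theta$. It is isometric to $H^2(W,\IZ)$ in the first two cases, and to the orthogonal complement of a vector in the OG10 lattice in the third. So its discriminant group is generated by two elements. Lemma \ref{lemma: eichler} gives $K\subset L'$.

The discriminant of $K$ is $8$, hence $K$ has index at most two in $L'$. Moreover $L'\neq L$. Indeed $\phi(2f)=j^*f$ is primitive by Proposition \ref{prop: types}, so $f\notin L'$.

If $k=4$, then $L'$ has discriminant $2$, so $L'=L_\theta$. If $k=5$, then $L$ is the only lattice in $K^\vee$ containing $K$ with index two (Lemma \ref{lemma: orbits}), so $L'=K$.
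\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The bijection and the dimension are given by Proposition \ref{prop: bij}, and the numbers of components by Lemma \ref{lemma: orbits}. Statements ($i$) and ($ii$) hold on $M_k$ by Lemma \ref{lemma: avoid} and Propositions \ref{prop: types} and \ref{prop: lattice}. They are preserved by deformation.

For ($iii$), consider first $Y_0\subset M_5$. Let $e\in H^2(W,\IZ)$ generate the orthogonal complement of $\phi(K)$. It is a $(1,1)$-class of negative square. The OG10 lattice has discriminant $3$, so the divisibility $\gamma$ of $e$ is $1$ or $3$, and
\[
8=|\mathrm{disc}(e^\perp)|=3|e^2|/\gamma^2 .
\]
Hence $\gamma=3$ and $e^2=-24$. By the classification of Mongardi and Onorati \cite{MO}, such a class is a wall divisor, and none of its multiples is the class of a prime exceptional divisor.

The pullback to $W$ of an ample class of $M_5$ is orthogonal to $e$, so it is not ample. Thus $W\to Y^\nu$ is not an isomorphism. The contracted curves have degree zero on $j^*L$, so they are dual to multiples of $e$, and the contraction is small. Symplectic resolutions deform along locally trivial families of the contracted variety \cite{BL1}. This gives ($iii$) for all $M$.

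It remains to prove the converse. Let $Y'$ be of $K3^{[5]}$-type, and fix a parallel transport operator $H^2(Y',\IZ)\cong H^2(Y_1,\IZ)\cong K$. The period of $Y'$ becomes a point of the period domain of $L$. By \cite[Theorem 1.1]{BL2}, it is the period of a marked variety $M$ which is a deformation of the marked variety $M_5$. The component of $M$ corresponding to $Y_1$ has the same period as $Y'$, and lies in the same connected component of the marked moduli space. By the global Torelli theorem (see \cite{Mar}), the two manifolds are bimeromorphic.

Finally, let $W'$ be of OG10-type, with a primitive $(1,1)$-class $e'$ of square $-24$ and divisibility $3$. The monodromy group of $W$ is the full group $O^+$ \cite{Ono}. By Eichler's criterion \cite{GHS}, there is thus a parallel transport operator from $W'$ to $W$ taking $e'$ to $\pm e$. The period of $W'$ then lies in $K\otimes\IC$, and we conclude in the same way.
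\end{proof}

\section{Geometrical examples}\label{sec: ex}

\begin{example}[$k=3$]
The twisted components are $2^{10}(2^{11}-1)$ isolated fixed points, permuted transitively by monodromy. On $M_3$, those with $\theta(f)=1$ are the $2^{20}$ theta characteristics of the branch sextic. The remaining $2^{20}-2^{10}$ points are supported on curves in $B_+$.
\end{example}

\begin{example}[$k=5$]
On $M_5$, take a conic $C$, its preimage $\Gamma$ of genus five, and a line bundle $A$ on $\Gamma$. Glue $\cO_\Gamma(D)\otimes A\otimes\iota^*A^{-1}$ to $\cO_R(D)$ at the twelve Weierstrass points of $\Gamma$. The resulting sheaf lies on an OG10 component if $\deg A$ is even, and on a $K3^{[5]}$ component if $\deg A$ is odd. Replacing $A$ by $A(w)$, for a Weierstrass point $w$, changes only the sign of the gluing at $w$. So a single change of sign passes from one deformation type to the other.
\end{example}

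\begin{example}[Polarizations of divisibility two]
Let $(X,h)$ be a very general polarized fourfold of $K3^{[2]}$-type, with $h^2=2d$ and divisibility two, so that $d\equiv3\pmod4$. By the surjectivity of the period map and the Torelli theorem, $X$ is the most singular locus of a variety of type $M_5$. The character $\theta(x)=(x,h)/2$ is canonically attached to $(X,h)$. It is represented by $(v+h)/2\in\tL$, so it is odd and $\epsilon(\theta)=(d+1)/4$.

If $d\equiv7\pmod8$, the corresponding component is of $K3^{[5]}$-type. It is polarized by the primitive class $2h\in\ker\theta$, which has square $8d$ and divisibility $8$.

If $d\equiv3\pmod8$, we obtain a manifold $W$ of OG10-type with the same transcendental lattice as $X$. Its N\'eron--Severi lattice contains $\IZ(2h)\oplus\IZ e$ with index $8$, so it has discriminant $3d$. The cases $d=3$ and $d=11$ attach in this way a tenfold of OG10-type to the variety of lines of a very general cubic fourfold and to a very general Debarre--Voisin fourfold.
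\end{example}

\appendix
\section{Lattices}\label{sec: app}

Write $\tL=\langle u_1,u_2\rangle\oplus\Lambda$, where $u_1,u_2$ is the standard basis of a hyperbolic plane, $v=u_1+u_2$ and $\delta=u_1-u_2$. Let $e_1,e_2$ be the standard basis of the first hyperbolic plane in $\Lambda$. Even characters of $L$ are represented by vectors $y$, and odd characters by vectors $u_1+y$, with $y\in\Lambda$ unique modulo $2\Lambda$.

If $(a,v)$ is odd, then $a^2/2$ modulo $2$ depends only on $[a]$, and it equals $\epsilon([a])$. Every isometry of $L$ extends to an isometry of $\tL$ fixing $v$. So parity and $\epsilon$ are invariant under $O(L)$.

\begin{lemma}\label{lemma: orbits}
The group $O^+(L)$ has three orbits on non-zero characters, represented by $e_1$, $u_1$ and $u_1+e_1+e_2$. They have respectively
\[
2^{22}-1,\qquad2^{10}(2^{11}+1),\qquad2^{10}(2^{11}-1)
\]
elements, of which $2^{21}$, $2^{20}$ and $2^{20}$ satisfy $\theta(f)=1$. In all cases $K=\ker\theta$ has $U^{\oplus2}$ as an orthogonal summand. If $\theta$ is even, $K$ has exactly two even overlattices of index two. If $\theta$ is odd, $K^\vee/K$ is cyclic of order $8$.
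\end{lemma}

\begin{proof}
By Eichler's criterion \cite{GHS}, a primitive vector of $\Lambda$ is equivalent under $O^+(\Lambda)$ to $e_1+ne_2$ for some $n$. So every non-zero class of $\Lambda/2\Lambda$ is equivalent to $e_1$ or to $e_1+e_2$. The reflection in the $(-2)$-vector $\delta+e_2$ takes $[e_1]$ to $[e_1+e_2]$, and $[u_1]$ to $[u_1+e_2]$. This gives the three orbits. The quadratic form $y^2/2$ on $\Lambda/2\Lambda$ is split of rank $22$, so it has $2^{21}+2^{10}$ zeros. This gives their sizes.

The classes of $f$ and $v$ are independent in $\tL/2\tL$. So exactly half of the $2^{22}$ characters of each parity satisfy $\theta(f)=1$. On the odd ones with $\theta(f)=1$, the involution $[a]\mapsto[a+f]$ changes $\epsilon$.

The three representatives vanish on the last two hyperbolic planes of $\Lambda$. For $\theta=[e_1]$, the lattice $K$ is the sum of $U(2)\oplus\langle-2\rangle$ and a unimodular lattice. Its discriminant form has exactly two non-zero isotropic elements. For $\theta=[a]$ odd, let $\bar a$ be the projection of $a$ to $L_\IQ$. Then $\bar a/2\in K^\vee$ and $2\bar a\in L$. Since $(2\bar a,a)=2a^2-(a,v)^2$ is odd, $2\bar a\notin K$. So $\bar a/2$ has order $8$ modulo $K$.
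\end{proof}

\begin{lemma}\label{lemma: eichler}
Let $\theta\neq0$ and $K=\ker\theta$. Let $L'\subset L_\IQ$ be an integral lattice of full rank which is stable under $G_\theta$. If the discriminant group of $L'$ is generated by two elements, then $K\subset L'$.
\end{lemma}

\begin{proof}
Let $I$ be the set of isotropic vectors $w\in K$ with $(w,K)=\IZ$. For $w\in I$ and $a\in K\cap w^\perp$, the Eichler transvection
\[
t_{w,a}(x)=x-(a,x)w+(w,x)a-\tfrac12a^2(w,x)w
\]
belongs to $G_\theta$. Since $K$ contains $U^{\oplus2}$, these transvections act transitively on $I$ \cite{GHS}, and $I$ generates $K$. Thus $(w,L')=c\IZ$, with $c\in\IQ_{>0}$ independent of $w\in I$, and $L'\subset cK^\vee$. Next,
\[
(t_{w,a}-1)(t_{w,b}-1)x=-(w,x)(a,b)\,w .
\]
Taking $(a,b)=1$, we get $cw\in L'$. So $cK\subset L'\subset cK^\vee$. As $L'$ is integral, $c$ is an integer.

Suppose that a prime $\ell$ divides $c$. The lattice $K\otimes\IZ_\ell$ has a unimodular orthogonal summand $K_0$ of rank at least $20$. Then $cK_0$ is an orthogonal summand of $L'\otimes\IZ_\ell$, and the discriminant group of $L'$ needs at least $20$ generators. This contradicts the assumption, so $c=1$.
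\end{proof}

\end{document}
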